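\documentclass[reqno]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[The 3D power-law Navier--Stokes equations]{Partial regularity for the 3D power-law Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Caffarelli--Kohn--Nirenberg theorem for 3D incompressible fluids whose stress is, up to lower order terms, a power law of index $m\in(9/5,11/5]$. Every suitable weak solution is H\"older continuous outside a closed set whose Hausdorff measure vanishes in the scaling dimension $(11-5m)/(3-m)$. The proof rests on a Liouville theorem for the power-law Stokes system and on the interpolation and iteration method of Dong and Wang \cite{DW}. For $m>2$ the result improves the bound $5-2m$ of Guo and Zhu \cite{GZ}, and for $m<2$ it requires no Newtonian viscosity.
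\end{abstract}
\maketitle

\section{Introduction and main results}

We study the interior regularity of solutions to the 3-dimensional system
\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u-\Div T+\nabla p=0,\qquad \Div u=0,
\end{equation}
for a velocity $u$, a pressure $p$, and a symmetric viscous stress $T$. Let $e(u)$ be the symmetric part of $\nabla u$ and let $S(\xi)=|\xi|^{m-2}\xi$. We assume throughout that $9/5<m\le 11/5$ and that
\begin{equation}\label{law}
|T-S(e(u))|\le \mu^{\beta}\,(\mu+|e(u)|)^{m-1-\beta}\quad\text{a.e.}
\end{equation}
for some constants $\mu\ge0$ and $\beta\in(0,m-1]$. After normalizing the leading coefficient, this covers the pure power law, Ladyzhenskaya's law $(\nu_0+|\xi|^{m-2})\xi$ with $m>2$, the Carreau law $(1+|\xi|^2)^{(m-2)/2}\xi$, and the Bingham and Herschel--Bulkley laws.

Set
\[
\alpha=\frac{m-1}{3-m},\qquad \sigma=\frac{2}{3-m}=1+\alpha,\qquad d=\frac{11-5m}{3-m}=3-2\alpha .
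\]
The system \eqref{NS}--\eqref{law} is preserved by the scaling
\begin{equation}\label{scaling}
u\to\lambda^\alpha u(\lambda^\sigma t,\lambda x),\qquad (p,T)\to\lambda^{2\alpha}(p,T)(\lambda^\sigma t,\lambda x),\qquad \mu\to\lambda^\sigma\mu,
\end{equation}
and the dissipation $\int|\nabla u|^m\,dxdt$ has dimension $d$. Let $\mathcal P^d_\sigma$ be the $d$-dimensional Hausdorff measure for the metric $\max\{|x-x'|,|t-t'|^{1/\sigma}\}$.

We work with suitable weak solutions, that is, weak solutions obeying the local energy inequality (Section \ref{sws}). The condition $m>9/5$ gives the compactness in $L_3$ on which this notion depends. Such solutions exist for all finite energy data; see \cite{BGMS} and Appendix \ref{app}. A point is \emph{regular} if $u$ is H\"older continuous near it, and $\Sigma$ denotes the relatively closed set of all other points. For Newtonian fluids the basic result is the following (see also \cite{Lin}).

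\begin{theorem}[Caffarelli--Kohn--Nirenberg \cite{CKN}]\label{thmCKN}
If $(u,p)$ is a suitable weak solution of the 3D Navier--Stokes equations, then $\mathcal P^1_2(\Sigma)=0$.
\end{theorem}

For power-law fluids the energy is critical at $m=11/5$ and supercritical below this value; see \cite{Lad,MNRR}. One therefore asks whether Theorem \ref{thmCKN} holds for $m\ne2$ with the scaling dimension $d$. The analogous question for fractional dissipation was answered in \cite{TY,CDM}. For Ladyzhenskaya's law with $m>2$, Guo and Zhu \cite{GZ} obtained the dimension bound $5-2m$. Beir\~ao da Veiga and Yang \cite{BY} obtained the bound $1$ for shear-thinning laws with a Newtonian part, which fall under the case $m=2$ of \eqref{law}. Criteria for the continuity of $\nabla u$ were given by Seregin \cite{Ser}. To our knowledge, the bound $d$ has not been proved for any $m\in(9/5,11/5)$ other than $2$.

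Our main theorem gives this bound in the whole range. The cylinders $Q(z_0,\rho)$ and the quantities $A$, $E$, $D$ used below are defined in Section \ref{notation}.

\begin{theorem}\label{thmmain}
There is a constant $\ep_*=\ep_*(m,\beta)>0$ with the following property. Let $(u,p)$ be a suitable weak solution of \eqref{NS}--\eqref{law} in an open subset of $\R\times\R^3$. Then each point $z_0$ of this set at which
\[
\limsup_{\rho\to0}\ \rho^{-d}\int_{Q(z_0,\rho)}|\nabla u|^m\,dz<\ep_*
\]
is regular. Consequently $\mathcal P^d_\sigma(\Sigma)=0$, and the set of singular times has zero $(11-5m)/2$-dimensional Hausdorff measure. If $m=11/5$, then $\Sigma$ is empty.
\end{theorem}

When $m>2$ we have $\sigma>2$, so the usual parabolic measure $\mathcal P^d_2(\Sigma)$ also vanishes, and
\[
(5-2m)-d=\frac{2(m-1)(m-2)}{3-m}>0 .
\]
We make no claim about the continuity of $\nabla u$ at regular points, or about the existence of singular points.

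Theorem \ref{thmmain} is deduced from two criteria at one scale.

\begin{theorem}\label{thmone}
There is $\ep_0=\ep_0(m,\beta)>0$ such that every suitable weak solution in $Q$ with
\[
A(1)+E(1)+D(1)+\mu\le\ep_0
\]
is H\"older continuous in $\overline{Q(1/2)}$.
\end{theorem}

\begin{theorem}\label{thmLq}
For each $q>9/m-2$ there is $\ep_1=\ep_1(m,\beta,q)>0$ such that every suitable weak solution in $Q$ with
\[
\norm{u}_{L_q(Q)}+D(1)+\mu\le\ep_1
\]
is H\"older continuous in $\overline{Q(1/4)}$.
\end{theorem}

For $m=2$ the condition on $q$ reads $q>5/2$, which is the range found for Newtonian fluids in \cite{HWZ,DW}. See \cite{GP,ABP,LCR} for other one-scale criteria in that case.

When $m\ne2$, neither the heat kernel nor the linear Stokes theory is available. Moreover, the pressure of a local solution has a harmonic part with no regularity in time, which obstructs estimates of time differences. We deal with both problems by a blow-up, in the manner of Simon \cite{Sim}, along cylinders adapted to the H\"older exponent as in \cite{DiB}. The limit solves the power-law Stokes system in all of $(-\infty,0)\times\R^3$, and its pressure has no harmonic part. We show that this limit is independent of $t$, and then that it is independent of $x$. The use of time differentiation to obtain H\"older continuity in low dimensions goes back to Ne\v{c}as and \v{S}ver\'ak \cite{NS}.

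We take two ideas from the paper of Dong and Wang \cite{DW} on Newtonian boundary regularity. The first is to measure the pressure only in $L^t_{\tilde q}L^x_1$ with $\tilde q>1$, and to recover the rest by a decomposition. The second is to bound each term on the right of the energy inequality by a weak norm times a power of the energy below one, and then to remove the energy by Young's inequality and an iteration over cylinders. We apply the second idea to differences of translates on expanding cylinders in Lemma \ref{lemdiff}, and in its original form in Section \ref{secLq}.

Section \ref{secpre} contains the definitions and some standard estimates. The Liouville theorem is proved in Section \ref{secliou}. Theorems \ref{thmone}, \ref{thmLq}, and \ref{thmmain} are proved in Sections \ref{secone}, \ref{secLq}, and \ref{secmain}, respectively. Appendix \ref{app} constructs suitable weak solutions on the torus.

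The letter $N$ stands for constants that depend on $m$, $\beta$, and any parameters indicated, and whose value may change between occurrences.

\section{Preliminaries}\label{secpre}

\subsection{Notation}\label{notation}
For $z_0=(t_0,x_0)$ let $Q(z_0,\rho)=(t_0-\rho^\sigma,t_0)\times B(x_0,\rho)$. We omit the center when it is the origin, and write $B=B(1)$, $Q=Q(1)$, and $m'=m/(m-1)$. The mean of $f(t,\cdot)$ over $B(\rho)$ is $[f]_\rho$. The quantities
\begin{gather*}
A(\rho)=\rho^{-d}\esssup_{-\rho^\sigma<t<0}\int_{B(\rho)}|u|^2\,dx,\qquad
E(\rho)=\rho^{-d}\int_{Q(\rho)}|\nabla u|^m\,dz,\\
D(\rho)=\rho^{-d-2\sigma/3}\norm{p-[p]_\rho}_{L^t_{3/2}L^x_1(Q(\rho))}
\end{gather*}
are invariant under \eqref{scaling}. We put $\Phi(u,p)=A(1)^{1/2}+E(1)^{1/m}+D(1)$.

By \eqref{law} and Young's inequality,
\begin{equation}\label{growth}
|T|\le N(\mu+|e(u)|)^{m-1},\qquad T:e(u)\ge\tfrac12|e(u)|^m-N\mu^m .
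\end{equation}
We also recall that, for $M=|\xi|+|\eta|>0$,
\begin{equation}\label{mono}
(S(\xi)-S(\eta)):(\xi-\eta)\ge N^{-1}M^{m-2}|\xi-\eta|^2,\qquad |S(\xi)-S(\eta)|\le NM^{m-2}|\xi-\eta| .
\end{equation}

On balls of radius comparable to one we use Korn's inequality $\norm{\nabla v}_{L_m}\le N\norm{e(v)}_{L_m}+N\norm{v}_{L_m}$ and two consequences of the H\"older and Sobolev inequalities. The first, on a cylinder over such a ball, is
\begin{equation}\label{int1}
\norm{v}_{L_{5m/3}}^{5m/3}\le N\norm{v}_{L^t_\infty L^x_2}^{2m/3}\big(\norm{\nabla v}_{L_m}^m+\norm{v}^m_{L^t_mL^x_2}\big).
\end{equation}
Note that $5m/3>3$. The second, for $\vartheta\in[0,1]$, is
\begin{equation}\label{int2}
\norm{v-[v]_1}_{L_r(B)}\le N\norm{v}_{L_2(B)}^{1-\vartheta}\norm{\nabla v}_{L_m(B)}^{\vartheta},\qquad \frac1r=\frac{1-\vartheta}2+\vartheta\Big(\frac1m-\frac13\Big).
\end{equation}

\subsection{Suitable weak solutions}\label{sws}
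A pair $(u,p)$, together with a stress $T$ satisfying \eqref{law}, is a suitable weak solution in a cylinder if the following hold there.

\textsl{i)} $u\in L^t_\infty L^x_2$, $\nabla u\in L_m$, and $p\in L_{3/2}$.

\textsl{ii)} The system \eqref{NS} holds in the sense of distributions.

\textsl{iii)} For each smooth $\psi\ge0$ vanishing near the parabolic boundary and a.e.\ $t$, the inequality
\begin{equation}\label{lei}
\int|v|^2\psi(t)\,dx+2\int^t\!\!\!\int T:e(v)\,\psi\le\int^t\!\!\!\int\Big\{|v|^2(\partial_t\psi+b\cdot\nabla\psi)+2(pv-Tv)\cdot\nabla\psi\Big\}
\end{equation}
holds with $v=b=u$.

In an open set we require this in every compactly contained cylinder. Testing \eqref{NS} with $c\psi$ shows that \eqref{lei} also holds with $v=u-c$ and $b=u$, for any constant vector $c$.

\begin{lemma}\label{lemeq}
Suppose that $\partial_tv-\Div T+\nabla p=0$ and $\Div v=0$ in a cylinder, where $v\in L^t_\infty L^x_2$, $\nabla v\in L_m$, $p\in L_{3/2}$, and $T\in L_{m'}$ is any symmetric tensor. Then \eqref{lei} holds with equality and with $b=0$.
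\end{lemma}
\begin{proof}
The identity holds for the space-time mollifications of $(v,T,p)$. Every term passes to the limit, since $v\in L_3$ by \eqref{int1}.
\end{proof}

Let $\mathcal RF=\Delta^{-1}\partial_{ij}F_{ij}$. This operator is bounded on $L_r(\R^3)$ for $1<r<\infty$.

\begin{lemma}\label{lemp}
Suppose that $\Delta p=\partial_{ij}F_{ij}$ in $B(R)$, with $p\in L_1$ and $F\in L_r$, $1<r<\infty$. Then $h=p-\mathcal R(F1_{B(R)})$ is harmonic in $B(R)$. For $\rho<R$ and any constant $c$,
\begin{multline*}
\norm{h-c}_{L_\infty(B(\rho))}+(R-\rho)\norm{\nabla h}_{L_\infty(B(\rho))}\\
\le N(r)(R-\rho)^{-3}\big(\norm{p-c}_{L_1(B(R))}+R^{3-3/r}\norm{F}_{L_r(B(R))}\big).
\end{multline*}
\end{lemma}
\begin{proof}
Combine the interior estimates for harmonic functions with the boundedness of $\mathcal R$.
\end{proof}

For a solution of \eqref{NS}, the lemma applies at a.e.\ time with $F=T-(u-c(t))\otimes(u-c(t))$, where the vector $c(t)$ is arbitrary.

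\section{A Liouville theorem}\label{secliou}

We fix
\[
\gamma=\frac1{20},\qquad \kappa=m-\gamma(m-2),\qquad \ell=\min\{m,2\},
\]
so that $\kappa\ge\ell>9/5$. Let $P(z_0,\rho)=(t_0-\rho^\kappa,t_0)\times B(x_0,\rho)$; in particular $P(1)=Q$. For $R>0$ we rescale velocities $u$, and pressures or stresses $f$, by
\begin{equation}\label{hscale}
u^R=R^{-\gamma}u(R^\kappa t,Rx),\qquad f^R=R^{(m-1)(1-\gamma)}f(R^\kappa t,Rx).
\end{equation}
Since $(m-1)(1-\gamma)=\kappa-1-\gamma$, this preserves the power-law Stokes system
\begin{equation}\label{stokes}
\partial_tu-\Div S(e(u))+\nabla p=0,\qquad\Div u=0 .
\end{equation}
Each of $\esssup_t\int|u|^2dx$, $\int|\nabla u|^mdz$, $\int|T|^{m'}dz$, and $\int T:e(u)\,dz$, taken over $P(R)$, equals $R^{3+2\gamma}$ times the rescaled quantity over $Q$. For the pressure,
\begin{equation}\label{pscale}
\norm{p-[p]_R}_{L^t_{3/2}L^x_1(P(R))}=R^{4+\gamma-\kappa/3}\norm{p^R-[p^R]_1}_{L^t_{3/2}L^x_1(Q)},
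\end{equation}
and $\gamma-\kappa/3<0$.

\begin{proposition}\label{propliou}
Let $(u,p)$ solve \eqref{stokes} in $(-\infty,0)\times\R^3$. Suppose that $p\in L_{3/2}(P(R))$ and $\Phi(u^R,p^R)\le K$ for all $R\ge1$. Then $u$ is constant.
\end{proposition}

In this section $N$ may depend on $K$. For each $R\ge1$ the pair $(u^R,p^R)$ satisfies the same hypotheses. The first lemma shows that the pressure is controlled by the stress alone.

\begin{lemma}\label{lemtail}
Let $\Delta\varpi=\partial_{ij}G_{ij}$ in $(-\infty,0)\times\R^3$. Suppose that $\norm{G^R}_{L_{m'}(Q)}\le L$ for all $R\ge1$, and that $\norm{\varpi^R-[\varpi^R]_1}_{L^t_{3/2}L^x_1(Q)}$ is bounded for $R\ge1$. Then
\[
\norm{\varpi-[\varpi]_2}_{L_{m'}(P(2))}\le NL .
\]
\end{lemma}
\begin{proof}
Let $G_2=G1_{B(4)}$ and $G_j=G1_{B(2^j)\setminus B(2^{j-1})}$ for $j\ge3$. Then $\norm{\mathcal RG_2}_{L_{m'}(P(2))}\le NL$. The gradient of the kernel of $\mathcal R$ is $O(|x|^{-4})$, so for $j\ge3$,
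\[
\norm{\nabla\mathcal RG_j}_{L^t_{m'}L^x_\infty(P(2))}\le N2^{-j(1+3/m')}\norm{G}_{L_{m'}(P(2^j))}\le NL\,2^{-j(1-2\gamma/m')}.
\]
These bounds are summable. By Lemma \ref{lemp} on $B(2^J)$ and \eqref{pscale}, the remainder $h_J=\varpi-\sum_{j=2}^J\mathcal RG_j$ satisfies
\[
\norm{\nabla h_J}_{L^t_{3/2}L^x_\infty(P(2))}=O\big(2^{J(\gamma-\kappa/3)}+2^{-J(1-2\gamma/m')}\big).
\]
Let $J\to\infty$ and use Fatou's lemma.
\end{proof}

In particular, under the hypotheses of Proposition \ref{propliou},
\begin{equation}\label{pm}
\norm{p-[p]_2}_{L_{m'}(P(2))}\le N .
\end{equation}

For $\tau\ge0$ and $y\in\R^3$ write $\delta f=f(t-\tau,x+y)-f(t,x)$, and set
\[
w=\delta u,\qquad G=\delta S(e(u)),\qquad\varpi=\delta p .
\]
For $R\ge R_0:=\max\{1,|y|,\tau^{1/\kappa}\}$ define
\[
Y(R)=\sup_{\lambda\ge R}\Big(\norm{w^\lambda}^2_{L^t_\infty L^x_2(Q)}+\int_QG^\lambda:e(w^\lambda)\,dz\Big),\qquad
Z(R)=\sup_{\lambda\ge R}\norm{w^\lambda}_{L_m(Q)} .
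\]
The function $w^\lambda$ is the difference of $u^\lambda$ for the shift $(\tau\lambda^{-\kappa},y/\lambda)$. Hence $Y+Z\le N$. The next lemma is the main estimate of this section.

\begin{lemma}\label{lemdiff}
Under the hypotheses of Proposition \ref{propliou}, for $R\ge R_0$ we have
\begin{gather}
Y(R)\le NZ(R)^\ell,\qquad \norm{\nabla w^R}_{L_m(P(2))}\le NZ(R)^{9/10},\label{d1}\\
\norm{G^R}_{L_{m'}(P(2))}+\norm{\varpi^R-[\varpi^R]_2}_{L_{m'}(P(2))}\le NZ(R)^{\ell-1}.\label{d2}
\end{gather}
\end{lemma}
\begin{proof}
Let $g=G:e(w)\ge0$ and $M=|e(u)|+|e(u)|(t-\tau,x+y)$. Since $|e(w)|\le M$, \eqref{mono} gives
\begin{align*}
|G|^{m'}\le Ng,\qquad |e(w)|&\le Ng^{1/2}M^{(2-m)/2}&&\text{if }m\le2,\\
|e(w)|^m\le Ng,\qquad |G|&\le Ng^{1/2}M^{(m-2)/2}&&\text{if }m\ge2 .
\end{align*}
The same inequalities hold after rescaling, and the rescaled $M$ is bounded in $L_m(Q)$. H\"older's inequality therefore gives $\norm{G^\lambda}_{L_{m'}(Q)}\le NY(R)^{1-1/\ell}$ for all $\lambda\ge R$. By Lemma \ref{lemtail},
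\begin{equation}\label{d3}
\norm{G^R}_{L_{m'}(P(2))}+\norm{\varpi^R-[\varpi^R]_2}_{L_{m'}(P(2))}\le NY(R)^{1-1/\ell}.
\end{equation}
Similarly, by the H\"older and Korn inequalities,
\begin{equation}\label{d4}
\norm{\nabla w^R}_{L_m(P(2))}\le NY(R)^{1/\max\{m,2\}}+NZ(R).
\end{equation}

Apply Lemma \ref{lemeq} to $(w^R,G^R,\varpi^R)$, with a function $\psi$ that equals one on $Q$ and vanishes near the parabolic boundary of $P(2)$. Using \eqref{d3}, we get
\begin{equation}\label{d5}
\norm{w^R}^2_{L^t_\infty L^x_2(Q)}+\int_QG^R:e(w^R)\,dz\le N\norm{w^R}^2_{L_2(P(2))}+NY(R)^{1-1/\ell}Z(R).
\end{equation}
If $m\ge2$, the first term on the right is at most $NZ(R)^2$. If $m<2$, we interpolate between $L_m$ and $L_{5m/3}$. By \eqref{int1} and \eqref{d4}, that term is then at most
\[
NZ(R)^{2\vartheta}\big(Y(R)^{1/2}+Z(R)\big)^{2-2\vartheta}
\]
for some $\vartheta\in(0,1)$.

Thus $Y(R)$ appears on the right of \eqref{d5} only with exponents less than one. By Young's inequality and $Z\le N$, the right side is at most $\frac12Y(R)+NZ(R)^\ell$. This bound is nonincreasing in $R$. Taking the supremum over all larger radii, we obtain
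\[
Y(R)\le\tfrac12Y(R)+NZ(R)^\ell .
\]
Since $Y(R)$ is finite, the first inequality in \eqref{d1} follows. The other two follow from \eqref{d3} and \eqref{d4}, because $\ell/\max\{m,2\}\ge9/10$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propliou}]
\emph{Step 1: Differences in space.} Let $\tau=0$. The bound on $\nabla u^\lambda$ gives $Z(R)\le N|y|/R$, and hence
\begin{equation}\label{space}
Y(R)\le N(|y|/R)^\ell .
\end{equation}
Now let $|y|\le1$, and fix $\chi\in C_0^\infty(B)$ with integral one. Moving the difference onto $\chi$ gives
\[
\Big|\int\chi\,\delta p\,dx\Big|\le N|y|\,\norm{p-[p]_2}_{L_1(B(2))}.
\]
Together with \eqref{pm} and \eqref{d2} for $R=1$, this yields
\begin{equation}\label{space2}
\norm{\delta S(e(u))}_{L_{m'}(P(2))}+\norm{\delta p}_{L_{m'}(P(2))}\le N|y|^{\ell-1}.
\end{equation}
The same estimate holds for $(u^R,p^R)$, uniformly in $R\ge1$.

\emph{Step 2: Differences in time.} Let $y=0$, $\tau>0$, and $R\ge R_0$. For $\ep\in(0,1]$ let $\varphi_\ep$ be a standard mollifier in $x$, supported in $B(\ep/2)$. Since $\nabla\varphi_\ep$ has integral zero, \eqref{stokes} and \eqref{space2} imply
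\[
\norm{\varphi_\ep*\partial_tu^R}_{L_{m'}((-2,0)\times B(3/2))}\le N\ep^{\ell-2}.
\]
A second convolution with $\varphi_\ep$ maps $L_{m'}(B(3/2))$ to $L_m(B)$ with norm at most $N\ep^{-3(m-2)_+/m}$. As $2-\ell+3(m-2)_+/m\le3/11$,
\[
\norm{\partial_t(\varphi_\ep*\varphi_\ep*u^R)}_{L^t_{m'}L^x_m((-2,0)\times B)}\le N\ep^{-3/11}.
\]
We integrate over time intervals of length $\tau R^{-\kappa}\le1$ and use Young's convolution inequality in $t$. With $a=\min\{1,2/m\}$, this gives
\[
\norm{\varphi_\ep*\varphi_\ep*w^R}_{L_m(Q)}\le N\ep^{-3/11}(\tau R^{-\kappa})^a .
\]
On the other hand, \eqref{d1} gives $\norm{w^R-\varphi_\ep*\varphi_\ep*w^R}_{L_m(Q)}\le N\ep Z(R)^{9/10}$. Adding the two bounds and taking the supremum over larger radii, we find
\[
Z(R)\le N\ep Z(R)^{9/10}+N\ep^{-3/11}(\tau R^{-\kappa})^a .
\]
If $Z(R)>0$, choose $\ep=cZ(R)^{1/10}$, where the constant $c$ is so small that $\ep\le1$ and the first term is at most $Z(R)/2$. In either case $Z(R)^{113/110}\le N(\tau R^{-\kappa})^a$. By \eqref{d1},
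\[
\norm{w}^2_{L^t_\infty L^x_2(P(R))}\le R^{3+2\gamma}Y(R)\le N(\tau)\,R^{3+2\gamma-\frac{110}{113}\kappa\ell a}.
\]
We have $\kappa\ell a\ge m^2$ if $m\le2$, and $\kappa\ell a\ge40/11$ if $m\ge2$. Hence
\[
\frac{110}{113}\,\kappa\ell a\ge\frac{110}{113}\cdot\frac{81}{25}>3.15>3+2\gamma .
\]
Letting $R\to\infty$ gives $w=0$. Since $\tau$ is arbitrary, $u$ is independent of $t$.

\emph{Step 3: Conclusion.} Return to $\tau=0$. Since $u$ is stationary, \eqref{space} gives
\[
\int_{B(R)}G:e(w)\,dx\le N|y|^\ell R^{3+2\gamma-\kappa-\ell}.
\]
The right side tends to zero as $R\to\infty$, because $\kappa+\ell>18/5$. By \eqref{mono}, $e(u)$ is constant, so $\nabla u$ is constant as well. Finally, $\int_{B(R)}|\nabla u|^m\,dx\le NR^{3+2\gamma-\kappa}=o(R^3)$, which forces $\nabla u=0$.
\end{proof}

\section{Proof of Theorem \ref{thmone}}\label{secone}

Let $z_0\in\overline{Q(1/2)}$ and $0<\rho\le1/2$. Then $P(z_0,\rho)\subset Q$, since $\sigma,\kappa>1$. Denote by $c(z_0,\rho)$ the mean of $u$ over $P(z_0,\rho)$. After translating $z_0$ to the origin, put
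\[
\Psi(z_0,\rho)=\Phi\big((u-c(z_0,\rho))^\rho,\ p^\rho\big),
\]
with the scaling \eqref{hscale}. We claim that, for $\ep_0$ small enough,
\begin{equation}\label{claim}
\Psi(z_0,2^{-j})\le1\qquad\text{for all }z_0\in\overline{Q(1/2)}\text{ and }j\ge1 .
\end{equation}
This implies that the mean oscillation of $u$ over $P(z_0,\rho)$ is at most $N\rho^\gamma$. The theorem then follows from Campanato's criterion for the metric $|x-x'|+|t-t'|^{1/\kappa}$.

\emph{Step 1: The blow-up sequence.} Suppose that \eqref{claim} fails for every $\ep_0$. Then there are solutions $(u_n,p_n)$ with $\Phi(u_n,p_n)+\mu_n\to0$, and points $z_n$, for which \eqref{claim} is false. Let $\rho_n$ be the largest dyadic radius with $\Psi(z_n,\rho_n)>1$. Since $\Psi(z_n,\rho)\le N(\rho)\Phi(u_n,p_n)$, we have $\rho_n\to0$.

Translate $z_n$ to the origin and set $c_n=c(z_n,\rho_n)$, $v_n=(u_n-c_n)^{\rho_n}$, and $\pi_n=p_n^{\rho_n}$. We normalize the pressure by $[\pi_n]_1=0$, and write $T_n$ for the rescaled stress. Then
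\begin{equation}\label{big}
\Phi(v_n,\pi_n)>1,\qquad\int_Qv_n\,dz=0 .
\end{equation}
For dyadic $\rho\in[\rho_n,1/4]$ we have
\[
|c(z_n,\rho)-c(z_n,2\rho)|\le N\rho^\gamma\Psi(z_n,2\rho)\le N\rho^\gamma .
\]
Summing these bounds gives $|c_n|\le N$ and
\begin{equation}\label{allR}
\Phi(v_n^R,\pi_n^R)\le N\qquad\text{for }1\le R\le1/(2\rho_n).
\end{equation}
The rescaled functions satisfy
\[
\partial_tv_n+b_n\cdot\nabla v_n-\Div T_n+\nabla\pi_n=0,\qquad b_n=\rho_n^{\kappa-1}c_n+\rho_n^{\kappa-1+\gamma}v_n,
\]
and \eqref{lei} holds with $v=v_n$ and $b=b_n$. Condition \eqref{law} holds with $\rho_n^{1-\gamma}\mu_n$ in place of $\mu$. Also,
\[
\Delta\pi_n=\partial_{ij}(F_n)_{ij},\qquad F_n=T_n-\rho_n^{\kappa-1+\gamma}v_n\otimes v_n .
\]

\emph{Step 2: The limit.} Fix $R\ge1$. By \eqref{allR}, \eqref{int1}, and \eqref{growth}, $v_n$ is bounded in $L_{5m/3}(P(R))$ and $T_n$ is bounded in $L_{m'}(P(R))$. Lemma \ref{lemp} on $B(2R)$ shows that $\pi_n$ is bounded in $L_{3/2}(P(R))$. The equation then bounds $\partial_tv_n$ in $L^t_{3/2}W^{-1}_{3/2}$. By the Aubin--Lions lemma we may assume that, on every $P(R)$,
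\begin{gather*}
v_n\to v\ \text{ and }\ b_n\to0\quad\text{in }L_3,\qquad\nabla v_n\rightharpoonup\nabla v\quad\text{in }L_m,\\
T_n\rightharpoonup\bar T\quad\text{in }L_{m'},\qquad\pi_n\rightharpoonup\pi\quad\text{in }L_{3/2}.
\end{gather*}
Moreover, $T_n-S(e(v_n))\to0$ in $L_{m'}$ by \eqref{law}. The limit satisfies $\partial_tv-\Div\bar T+\nabla\pi=0$.

To identify $\bar T$, let $0\le\psi\in C_0^\infty((-\infty,0)\times\R^3)$. The right side of \eqref{lei} for $v_n$ converges to the right side of the equality for $v$ in Lemma \ref{lemeq}. Therefore
\[
\limsup_{n\to\infty}\int S(e(v_n)):e(v_n)\,\psi\,dz\le\int\bar T:e(v)\,\psi\,dz .
\]
By monotonicity, for every symmetric $\Xi\in L_{m,\mathrm{loc}}$,
\[
\int(\bar T-S(\Xi)):(e(v)-\Xi)\,\psi\,dz\ge0 .
\]
Taking $\Xi=e(v)\pm s\Theta$ and letting $s\downarrow0$ gives $\bar T=S(e(v))$. This is Minty's argument.

Thus $(v,\pi)$ solves \eqref{stokes}, and it inherits the bounds \eqref{allR} for all $R\ge1$. Proposition \ref{propliou} and \eqref{big} show that $v=0$.

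\emph{Step 3: The contradiction.} Since $v_n\to0$ in $L_3(P(2R))$, the right side of \eqref{lei} tends to zero for a cut-off function adapted to $P(R)\subset P(2R)$. By \eqref{growth} and Korn's inequality, for every $R$,
\[
\norm{v_n}_{L^t_\infty L^x_2(P(R))}+\norm{\nabla v_n}_{L_m(P(R))}\to0 .
\]
Hence $F_n\to0$ in $L_{3/2}(P(R))$. Now Lemma \ref{lemp} on $B(R)$, together with \eqref{pscale} and \eqref{allR}, gives for $R\ge2$
\[
\limsup_{n\to\infty}\norm{\pi_n}_{L^t_{3/2}L^x_1(Q)}\le NR^{-4}\limsup_{n\to\infty}\norm{\pi_n-[\pi_n]_R}_{L^t_{3/2}L^x_1(P(R))}\le NR^{\gamma-\kappa/3}.
\]
Letting $R\to\infty$, we conclude that $\Phi(v_n,\pi_n)\to0$. This contradicts \eqref{big} and proves the theorem.\qed

\section{A criterion in terms of the $L_q$ norm}\label{secLq}

Here we follow the scheme of \cite[Section 4 and Appendix A]{DW}. Constants may depend on $q$.

\begin{proof}[Proof of Theorem \ref{thmLq}]
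Since $2<9/m-2<3$, we may assume that $2<q\le3$. We may also assume that $\ep_1\le1$ and $[p]_1=0$. For $k\ge1$ let $\rho_k=1-2^{-k}$, $Q_k=Q(\rho_k)$, and
\[
\mathcal E_k=\norm{u}^2_{L^t_\infty L^x_2(Q_k)}+\norm{\nabla u}^m_{L_m(Q_k)},\qquad X_k=\norm{u}_{L_3(Q_k)} .
\]
The sequence $\mathcal E_k$ is bounded. As $\norm{u}_{L_2(Q)}\le N$, we have $\norm{u}^m_{L^t_mL^x_2(Q_k)}\le N(1+\mathcal E_k)$. Thus \eqref{int1} gives
\[
\norm{u}_{L_{5m/3}(Q_k)}\le N(1+\mathcal E_k)^{(m+3)/(5m)}.
\]
Define $\vartheta\in(0,1]$ and $\omega$ by
\[
\frac13=\frac\vartheta q+\frac{3(1-\vartheta)}{5m},\qquad\omega=\frac{3(1-\vartheta)(m+3)}{5m}.
\]
The condition $q>9/m-2$ is equivalent to $\omega<1$. By H\"older's inequality and \eqref{growth},
\begin{equation}\label{Xk}
X_k\le N\ep_1^\vartheta(1+\mathcal E_k)^{\omega/3},\qquad\norm{T}_{L_{3/2}(Q_k)}\le N(1+\mathcal E_k)^{1/m'} .
\end{equation}

Use \eqref{lei} with a cut-off function adapted to $Q_k\subset Q_{k+1}$. By \eqref{growth} and Korn's inequality,
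\[
\mathcal E_k\le N2^k\Big(X_{k+1}^2+X_{k+1}^3+\norm{|T|+|p|}_{L_{3/2}(Q_{k+1})}X_{k+1}\Big)+NX_{k+1}^m+N\mu^m .
\]
Lemma \ref{lemp} on $B(\rho_{k+2})$, with $r=3/2$ and $c=0$, gives
\[
\norm{p}_{L_{3/2}(Q_{k+1})}\le N2^{3k}\big(\ep_1+\norm{T}_{L_{3/2}(Q_{k+2})}+X_{k+2}^2\big).
\]
Let $\omega_1=\max\{\omega,1/m'+1/3\}<1$ and $s=4/(1-\omega_1)$. Combining the last two estimates with \eqref{Xk} and Young's inequality, we obtain for every $\eta>0$
\[
\mathcal E_k\le N2^{4k}\ep_1^\vartheta(1+\mathcal E_{k+2})^{\omega_1}\le\eta\,\mathcal E_{k+2}+N(\eta)2^{sk}\ep_1^\vartheta .
\]
Take $\eta=2^{-2s-1}$ and iterate over odd $k$. Since $\mathcal E_k$ is bounded, we get $\mathcal E_1\le N\ep_1^\vartheta$. Also $D(1/2)\le N\ep_1$. For small $\ep_1$, Theorem \ref{thmone} therefore applies in $Q(1/2)$ after the rescaling \eqref{scaling}.
\end{proof}

\section{Proof of Theorem \ref{thmmain}}\label{secmain}

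Let $H(\rho)=A(\rho)+D(\rho)^2$.

\begin{lemma}\label{lemdecay}
Let $(u,p)$ be a suitable weak solution in $Q$ with $E(1)^{1/m}\le\delta$ and $\mu\le\delta$, where $\delta\in(0,1]$. Then for $\theta\in(0,1/4]$,
\[
H(\theta)\le N\theta^{1/3}H(1)+N(\theta)\,\delta^{1/2}(1+H(1)).
\]
\end{lemma}
\begin{proof}
Write $A=A(1)$, $D=D(1)$, $c(t)=[u]_1(t)$, and $\tilde u=u-c$. Then $|c|\le NA^{1/2}$. By the Poincar\'e inequality and \eqref{growth},
\[
\norm{\tilde u}_{L_m(Q)}\le N\delta,\qquad\norm{T}_{L_{m'}(Q)}\le N\delta^{1/2}.
\]
We apply \eqref{int2} twice. With $\vartheta=1/2$ and $s=6m/(m+6)\in(1,m')$, it gives
\begin{equation}\label{u2}
\norm{|\tilde u|^2}_{L^t_mL^x_s(Q)}\le N\delta A^{1/2}.
\end{equation}
With $r=3$ we have $\vartheta=m/(5m-6)$, so that $1\le3\vartheta\le m$. Hence
\begin{equation}\label{u3}
\int_Q|\tilde u|^3\,dz\le NA^{3(1-\vartheta)/2}\delta^{3\vartheta}\le N\delta(1+A).
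\end{equation}

Decompose $p=p_1+p_2+h$ in $B$, where $p_1=\mathcal R(T1_B)$ and $p_2=-\mathcal R(\tilde u\otimes\tilde u\,1_B)$. On $Q$ we have
\[
\norm{p_1}_{L_{m'}}\le N\delta^{1/2},\qquad\norm{p_2}_{L^t_{3/2}L^x_1}\le N\delta A^{1/2},\qquad\norm{p_2}_{L_{3/2}}\le N\norm{\tilde u}_{L_3}^2 .
\]
By Lemma \ref{lemp} with $r=s$,
\[
\Lambda:=\norm{\nabla h}_{L^t_{3/2}L^x_\infty((-1,0)\times B(1/2))}\le ND+N\delta^{1/2}(1+A^{1/2}).
\]
Since $4-d-2\sigma/3=(1+4\alpha)/3>1$, it follows that
\begin{equation}\label{Dtheta}
D(\theta)\le N\theta D+N(\theta)\,\delta^{1/2}(1+A^{1/2}).
\end{equation}

Next use \eqref{lei} with a cut-off function $\psi$ adapted to $Q(\theta)\subset Q(2\theta)$. Functions of $t$ alone integrate to zero against $u\cdot\nabla\psi$. Thus
\begin{multline*}
\theta^dA(\theta)\le N\mu^m+N\theta^{-\sigma}\int_{Q(2\theta)}|u|^2\,dz\\
+\frac N\theta\int_{Q(2\theta)}\Big(\big||u|^2-|c|^2\big|+|T|+|p_1|+|p_2|+|h-h(t,0)|\Big)|u|\,dz .
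\end{multline*}
By \eqref{u2}, the second term on the right is at most $N\theta^3A+N(\theta)\delta A^{1/2}$. We have $\big||u|^2-|c|^2\big||u|\le N(|\tilde u|^3+|c|^2|\tilde u|)$. Together with \eqref{u3} and the bounds on $T$, $p_1$, and $p_2$, this gives
\[
\int_Q\Big(\big||u|^2-|c|^2\big|+|T|+|p_1|+|p_2|\Big)|u|\,dz\le N\delta^{1/2}(1+A).
\]
Finally, by H\"older's inequality,
\[
\frac1\theta\int_{Q(2\theta)}|h-h(t,0)||u|\,dz\le N\theta^{3/2+\sigma/3}\Lambda A^{1/2}.
\]
As $\alpha>2/3$, both $3-d=2\alpha$ and $3/2+\sigma/3-d=7(2\alpha-1)/6$ exceed $1/3$. Hence
\[
A(\theta)\le N\theta^{1/3}(A+D^2)+N(\theta)\,\delta^{1/2}(1+A).
\]
Adding the square of \eqref{Dtheta} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
We may take $z_0=0$. Fix $\theta$ in Lemma \ref{lemdecay} so that $N\theta^{1/3}\le1/4$. Let $\delta\in(0,1]$ satisfy $N(\theta)\delta^{1/2}\le1/4$, and put $\ep_*=\delta^m$. For all small $\rho$ we have $E(\rho)\le\delta^m$ and $\rho^\sigma\mu\le\delta$. By \eqref{scaling} and the lemma,
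\[
H(\theta\rho)\le\tfrac12H(\rho)+N(\theta)\delta^{1/2}.
\]
Iterating, we find arbitrarily small radii $\rho$ with $H(\rho)\le3N(\theta)\delta^{1/2}$.

Rescale such a radius to one. If $\delta$ was chosen small enough, \eqref{int1} shows that
\[
\norm{u}_{L_3(Q)}+D(1)+\mu<\ep_1(m,\beta,3).
\]
This strict inequality persists when $Q$ is translated slightly forward in time. Theorem \ref{thmLq}, applied in the translated cylinder, shows that $u$ is H\"older continuous in a full neighborhood of the origin.

It remains to estimate $\Sigma$. If $d=0$, the hypothesis just used holds at every point, so $\Sigma$ is empty. Let $d>0$, and let $\Sigma'\subset\Sigma$ be compact. Let $U\supset\Sigma'$ be open and compactly contained in the domain. Each $z\in\Sigma'$ is the center of arbitrarily small balls of our metric that lie in $U$ and whose radii $\rho$ satisfy
\[
\int_{Q(z,\rho)}|\nabla u|^m\,dz\ge\tfrac12\ep_*\rho^d .
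\]
The cylinder $Q(z,\rho)$ lies in the corresponding ball. The Vitali covering lemma thus gives
\[
\mathcal P^d_\sigma(\Sigma')\le N\ep_*^{-1}\int_U|\nabla u|^m\,dz .
\]
Since $d<3+\sigma$, the set $\Sigma'$ has Lebesgue measure zero. Shrinking $U$ now yields $\mathcal P^d_\sigma(\Sigma')=0$, and hence $\mathcal P^d_\sigma(\Sigma)=0$. The statement on singular times follows by projection, as $d/\sigma=(11-5m)/2$.
\end{proof}

\appendix
\section{Existence of suitable weak solutions}\label{app}

The following result is not new. We include a proof, by the truncation method used in \cite{Wolf}, to show that Theorem \ref{thmmain} applies to global solutions with arbitrary data.

\begin{theorem}
Let $\mathcal T$ be a continuous, strictly monotone map of symmetric matrices such that $\mathcal T(0)=0$ and $T=\mathcal T(e(u))$ satisfies \eqref{law} for every $u$. Then each divergence-free $u_0\in L_2(\mathbb T^3)$ is the initial value of a suitable weak solution in $(0,\infty)\times\mathbb T^3$ with this stress.
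\end{theorem}
\begin{proof}
Replace $u\cdot\nabla u$ by $(\varphi_{1/n}*u)\cdot\nabla u$. Galerkin's method and Minty's argument \cite[Chapter 2]{Lions} give solutions $u_n$ with $\partial_tu_n\in L^t_{m'}W^{-1}_{m'}$. They satisfy the global energy equality, and \eqref{lei} with equality and drift $b_n=\varphi_{1/n}*u_n$.

We work on a finite time interval. Let $T_n=\mathcal T(e(u_n))$, and write the pressure as $\pi_n+\pi_n'$, where $\pi_n=\mathcal RT_n$. Then $T_n$ and $\pi_n$ are bounded in $L_{m'}$, and $\pi_n'$ is bounded in $L_{3/2}$. Moreover, $f_n=b_n\cdot\nabla u_n+\nabla\pi_n'$ is bounded in $L_{5m/8}$, and $5m/8>1$. Along a subsequence, $u_n\to u$ in $L_3$.

Let $w=u_n-u_k$, $g=(T_n-T_k):e(w)\ge0$, and $\chi_j=(1+4^j|w|^2)^{-1/2}$. The field $\chi_jw$ is the gradient, with respect to $w$, of a nonnegative function of $w$ that vanishes at $w=0$. Also,
\[
|\nabla(\chi_jw)-\chi_j\nabla w|\le\omega(2^j|w|)|\nabla w|,\qquad\omega(s)=s^2(1+s^2)^{-3/2}.
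\]
Testing the difference of the equations with $\chi_jw$ therefore gives
\[
\int\chi_jg\,dz\le N\int\omega(2^j|w|)|\nabla w|\big(|T_n-T_k|+|\pi_n-\pi_k|\big)\,dz+\int|f_n-f_k||\chi_jw|\,dz .
\]
The last term tends to zero as $n,k\to\infty$, because $\chi_jw$ is bounded and tends to zero in measure. Since $\sum_j\omega(2^js)\le N$, averaging over $1\le j\le J$ yields
\[
\limsup_{n,k\to\infty}\int\chi_Jg\,dz\le N/J .
\]
For fixed $J$, $\chi_J\to1$ in measure. Hence $g\to0$ in measure. Strict monotonicity and the bound on $e(u_n)$ in $L_m$ then imply that $e(u_n)\to e(u)$ in measure. We can now pass to the limit in the equation and, by Fatou's lemma, in \eqref{lei}. A diagonal argument covers all times.
\end{proof}

\end{document}
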